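\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\Acal{{\mathcal A}}
\def\GL{\operatorname{GL}}
\def\CAT{\operatorname{CAT}}
\def\Min{\operatorname{Min}}
\def\bdy{\partial}
\def\gap{\vspace{.3cm}\noindent}

\begin{document}
\title{A closed properly convex manifold without non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is a closed, irreducible, properly convex, real-projective $7$-manifold whose fundamental group does not act geometrically on any $\CAT(0)$ space. Hence in every dimension $n\ge 7$ some closed properly convex manifold has no Riemannian metric of non-positive sectional curvature.
\end{abstract}

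\maketitle

A \emph{properly convex manifold} is a quotient $M=\Omega/\Gamma$, where $\Omega$ is a bounded convex set with non-empty interior in an affine patch of $\RR P^n$, and $\Gamma$ is a discrete group of projective maps acting freely on $\Omega$. It is \emph{irreducible} if $\Omega$ is not the join of two convex sets in disjoint subspaces. A group is $\CAT(0)$ if it acts \emph{geometrically}, that is properly, cocompactly and isometrically, on a proper $\CAT(0)$ space.

The Hilbert metric on $\Omega$ is $\CAT(0)$ only for an ellipsoid \cite{KS}. Nevertheless the analogy with non-positive curvature guides much of the subject. There is a flat torus theorem \cite{IZ1}, a rank rigidity theorem \cite{Zi}, and a theory of Morse geodesics \cite{IW}; see also \cite{RSS}. Cooper and Tillmann \cite{CT} show that if the ends of $M$ are generalized cusps, and $\pi_1M$ is hyperbolic rel the ends, then the maximal flats in the frontier of $\Omega$ are disjoint, much as for a $\CAT(0)$ space with isolated flats. Up to dimension three the analogy has a simple explanation: by Benoist \cite{Be} and Leeb \cite{Le}, a closed properly convex manifold carries some other metric that is non-positively curved. We show that this explanation fails in general. Flats can overlap in a pattern that no cocompact $\CAT(0)$ space allows.

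\begin{theorem}[convex does not imply $\CAT(0)$]\label{main}
There is a closed, irreducible, properly convex $7$-manifold whose fundamental group is not $\CAT(0)$.
\end{theorem}

\begin{corollary}[no non-positively curved metric]\label{cor}
For every $n\ge7$ there is a closed properly convex $n$-manifold that is not homotopy equivalent to a compact, locally $\CAT(0)$ space. In particular it has no Riemannian metric of non-positive sectional curvature.
\end{corollary}

These groups are linear, and act properly on the symmetric space of $\operatorname{SL}(n+1,\RR)$, so it is cocompactness that fails. We do not decide whether a finite cover of our manifold is non-positively curved, nor whether there are strictly convex examples. A word hyperbolic group that is not $\CAT(0)$ has recently been announced in \cite{OA}; we make no use of it.

\gap
\emph{Sketch proof of (\ref{main}).}
The group contains $\ZZ^3=\langle s_1,s_2,s_3\rangle$. In a $\CAT(0)$ space the $s_i$ are the vertices of a spherical triangle at infinity, and $z=s_1s_2s_3$ is a point inside it. Certain conjugates of $\ZZ^3$ fit together in cycles of six. These give closed geodesics in the Tits boundary, which have length at least $2\pi$. It follows that, on average, $z$ is at distance at least $\pi/3$ from each side of the triangle, and two of the angles are at most $2\pi/3$. This is impossible.

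To realize the configuration we bend an arithmetic hyperbolic $6$-manifold with corners, blow up three orthogonal families of cone singularities, thicken the result, and reflect in mirrors. This gives a compact $7$-manifold with strictly convex boundary. To close it up, we cut it into hyperbolic polyhedra and replace the non-compact faces by compact hyperbolic manifolds with corners, in order of increasing dimension.\qed

\gap
Section~\ref{sec:convex} contains three general lemmas. The manifold with boundary is built in Section~\ref{sec:build} and closed up in Section~\ref{sec:close}. The obstruction is in Section~\ref{sec:hex}.

Bending around a cone singularity is due to Kapovich \cite{Ka}, and blowing up disjoint singularities to Blayac and Viaggi \cite{BV}. Riemannian blow-ups along orthogonal families appear in \cite{AS}. The filling lemma (\ref{fill}) is in the spirit of Calegari's work on immersed surfaces \cite{Ca}. Short loops obstruct non-positive curvature in \cite{BM}, and patterns of flat tori do so in \cite{Le, St}.

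\section{Convexity functions}\label{sec:convex}

Projective manifolds are modelled on the sphere of rays in a vector space $V$. A \emph{function} on such a manifold is a function on the cone over it that is homogeneous of degree one. A \emph{segment} is an affine segment in this cone that is not contained in a ray. The boundary is \emph{strictly convex} if it is locally convex and contains no segment.

A \emph{convexity function} is a positive, locally Lipschitz, locally concave function $U$ that is not affine on any segment. We allow $U$ to be defined only up to locally constant factors. The \emph{normalized holonomy} is the lift of the holonomy to $\GL(V)$ that preserves $U$ on the universal cover. The following is a version of Koszul's criterion \cite{Ko}; compare \cite{CLT}.

\begin{lemma}\label{koszul}
Suppose $M$ is a compact, connected projective manifold with locally convex, possibly empty, boundary. If $M$ has a convexity function then $M$ is properly convex.
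\end{lemma}
\begin{proof}
Let $C$ be the cone over the universal cover, with a Riemannian metric that is invariant under the cocompact group $\pi_1M\times\RR_+$. Then $f=-\log U$ is $L$-Lipschitz for some $L$, and is strictly convex along affine paths. By compactness there are $\delta,\epsilon>0$ such that $f(a)+f(b)-2f((a+b)/2)\ge\epsilon$ whenever $[a,b]$ has length $\delta$. If $c:[0,1]\to C$ is affine and has length at least $k\delta$, then the slope of $f\circ c$ increases by at least $2\epsilon k$. Hence
$$2\epsilon k\le L\,(|c'(0)|+|c'(1)|).$$
Now move one endpoint of an affine path continuously in the interior of $C$. The inequality keeps the paths in a compact set. By local convexity, a limit with endpoints in the interior lies in the interior, so the motion can always be continued. Thus any two interior points are joined by an affine path, and by taking limits so are any two points. Therefore the developing map is injective with convex image. The interior of the image contains no complete affine line, because $U$ would be constant on it.
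\end{proof}

A \emph{reflection} is a map $x\mapsto x-\alpha(x)v$ with $\alpha(v)=2$. Its \emph{mirror} is $\ker\alpha$, and we always work on the side $\alpha\le0$. A concave function $\phi$ on a region bounded by mirrors is \emph{monotone} if $\phi(x-\epsilon v)\le\phi(x)$ for small $\epsilon>0$ whenever $x$ lies on the mirror of $(\alpha,v)$ and on no other. Minima of monotone functions, and geometric means of positive ones, are monotone.

\begin{lemma}\label{reflect}
Suppose the reflections $(\alpha_i,v_i)$ fix $p$, and for $i\ne j$ the numbers $\alpha_i(v_j)$ and $\alpha_j(v_i)$ are both zero, or are both negative with product $1$. Suppose the pairs of the second kind form the diagram of a finite Coxeter group $W$. Then the reflections generate $W$, with fundamental domain $\{\alpha_i\le0\text{ for all }i\}$. A monotone function on this domain near $p$ extends to a $W$-invariant concave function near $p$.
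\end{lemma}
\begin{proof}
The diagram is a forest, so after rescaling $(\alpha_i(v_j))$ is the usual Cartan matrix, and the first statement is standard \cite{Vi}. Suppose a line crosses a single mirror at $x$ in the direction $w+v$, with $w\in\ker\alpha$. Directional derivatives of a concave function are superadditive, so
$$\phi'(x;w-v)+\phi'(x;-w-v)\le\phi'(x;-2v)\le0.$$
Thus the extension is concave on generic lines, and hence on all lines.
\end{proof}

Let $K\ne\QQ$ be a totally real number field with ring of integers $\mathcal O$. A quadratic form on $K^{k+1}$ is \emph{admissible} if it has signature $(k,1)$ and its other Galois conjugates are definite. Such a form has no isotropic vectors over $K$, and its integral isometries form a cocompact lattice acting on $\HH^k$. We write $\langle\cdot,\cdot\rangle$ for the form and its dual. Given $K$-rational covectors $\ell_1,\dots,\ell_m$ that define hyperplanes in $\HH^k$, and an integer $N$, say that $\ell$ has \emph{type} $i$ if
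$$\ell\in\ell_i+N\mathcal O^{k+1}\qquad\text{and}\qquad\langle\ell,\ell\rangle=\langle\ell_i,\ell_i\rangle.$$
Types are preserved by a torsion-free subgroup of finite index in the lattice.

\begin{lemma}\label{congruence}
Given $R$, the following holds for large $N$. If $\ell,\ell'$ have types $i,j$ and their hyperplanes are within distance $R$, then $\langle\ell,\ell'\rangle=\langle\ell_i,\ell_j\rangle$. Hence a family of such hyperplanes that are pairwise within distance $R$ has distinct types, and is congruent to the corresponding subfamily of $\{\ker\ell_i\}$.
\end{lemma}
\begin{proof}
The number $\langle\ell,\ell'\rangle-\langle\ell_i,\ell_j\rangle$ lies in $N$ times a fixed fractional ideal. It is bounded in terms of $R$, and its other conjugates are bounded by Cauchy--Schwarz. So it is zero when $N$ is large. Since there are no isotropic vectors, the inner products determine the linear relations, and Witt's theorem gives the rest.
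\end{proof}

\section{A manifold with strictly convex boundary}\label{sec:build}

Let $V=\RR^8$ have basis $e_0,\dots,e_3,f_0,\dots,f_3$, with dual coordinates $x_i,y_i$. Put
$$V_0=\langle e_1,e_2,e_3,f_0\rangle,\qquad V_j=\langle e_0,e_j,f_j\rangle\quad(j=1,2,3).$$
A reflection has \emph{support} $V_i$ if it fixes the basis vectors outside $V_i$, and sends each basis vector of $V_i$ to a vector of $V_i$ all of whose coordinates in $V_i$ are non-zero.

For $n\in\ZZ^3$ with $n_1+n_2+n_3=0$, let $\sigma_n$ be the reflection given by
$$\alpha_n=y_0-\sum_{j=1}^3 2^{-n_j}x_j,\qquad v_n=14f_0+4\sum_{j=1}^3 2^{n_j}e_j.$$
It has support $V_0$. Define
$$h(x)=\min_n\sum_j2^{-n_j}x_j,\qquad P=\{x_1,x_2,x_3>0,\ 0\le y_0\le h(x)\}\subset V_0.$$
When $n$ realizes the minimum, the three terms are within a factor $2$ of each other. Therefore
\begin{equation}\label{hbound}
3(x_1x_2x_3)^{1/3}\le h(x)\le6(x_1x_2x_3)^{1/3}.
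\end{equation}
For the same reason, two different minimizers $m,n$ differ by a permutation of $(1,-1,0)$. Then $\alpha_m(v_n)=14-4(2+1+\frac12)=0$. So at most three of these mirrors meet at a point of $P$, their reflections commute, and they have different \emph{colors} $n_1-n_2\in\ZZ/3$.

\begin{theorem}\label{bounded}
There is a compact, properly convex $7$-manifold $M_0=\Omega_0/\Gamma_0$ with strictly convex boundary, and a convexity function whose normalized holonomy is defined over a totally real number field. There is a projective group $\Gamma_1$ that preserves $\Omega_0$ and contains $\Gamma_0$ as a normal subgroup of finite index. Moreover:
\begin{itemize}
\item[1)] $\Gamma_0$ contains $A=\langle s_1,s_2,s_3\rangle$, where $s_j$ multiplies $e_j,f_j,f_0$ by $\lambda,\mu_j,\lambda^{1/3}$, fixes the other basis vectors, and $\lambda>\mu_j>1$.
\item[2)] $\Gamma_1$ contains the $\sigma_n$, the reflections $y_i\mapsto-y_i$, and reflections $\tau_j,\tau_j'$ with support $V_j$. With $\sigma=\sigma_{(0,0,0)}$,
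$$(\sigma\tau_1)^3=(\sigma\tau_2)^3=(\sigma\tau_3)^3=(\tau_1'\tau_2')^3=(\tau_1'\tau_3')^3=1.$$
\item[3)] There is a diagonal $g\in\Gamma_1$ with $\tau_jg\in\Gamma_0$ for all $j$.
\item[4)] $A$ acts cocompactly on $e_0+P$, which lies over the interior of $\Omega_0$.
\end{itemize}
\end{theorem}

The proof occupies the rest of this section.

\gap
\emph{A hyperbolic polyhedron.} Put $a_1=(\sqrt5-2)/3$ and $a_2=a_3=\sqrt5/3$. The form
$$-x_0^2+\sum_{j=1}^3a_j(\xi_j^2+100\eta_j^2)$$
is admissible over $\QQ(\sqrt5)$. Let $O=e_0\in\HH^6$ and $\varphi=(1+\sqrt5)/2$. We use twenty covectors.

The \emph{$j$-walls} are $\eta_j$ and $\xi_j$, called \emph{odd}, and $\xi_j-\eta_j$ and $\xi_j+\varphi\eta_j$, called \emph{even}. They cut the $j$-th coordinate plane into acute sectors, each with one odd and one even side. The largest angle is $\theta_0=\arctan10$, and occurs only between $\eta_j$ and $\xi_j-\eta_j$.

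Put $\nu=1/a_2-1<1$, so that $1/a_1-1=4/\nu$. The \emph{$S$-mirrors} are
$$\omega_1=\tfrac\nu2(\xi_1-x_0),\qquad\omega_j=\xi_j-x_0,\qquad\omega_1+\omega_j\qquad(j=2,3).$$
Each has square $\nu$. Also $\langle\omega_1,\omega_j\rangle=-\nu/2$ and $\langle\omega_2,\omega_3\rangle=-1$. Thus $\omega_1,\omega_j,\omega_1+\omega_j$ meet at angles $\pi/3$, and the other pairs are ultraparallel. Since $(1-a_j)(1+\varphi^2/100)<1$, the mirror $\omega_j$ is ultraparallel to the three $j$-walls other than $\eta_j$. It is orthogonal to the remaining walls. The mirror $\omega_1+\omega_j$ is the reflection of each of $\omega_1,\omega_j$ in the other, so it too is orthogonal or ultraparallel to each wall.

The \emph{$T$-mirror} $T_j$ is a rational hyperplane orthogonal to the ray $\xi_j=\eta_j>0$ in the $j$-th plane, at a large distance $d_j$ from $O$. The endpoint of this ray is not in the closure of an $S$-mirror, or of a wall that does not contain the ray. So we may choose $T_j$ to be ultraparallel to all the other hyperplanes, except the walls that contain the ray, which it meets orthogonally.

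A \emph{pencil} is the set of four $j$-walls, or a triple $\omega_1,\omega_j,\omega_1+\omega_j$. Two of the hyperplanes that cross are orthogonal or lie in a pencil. Any two covectors in a pencil generate the others over $\mathcal O=\ZZ[\varphi]$.

Apply (\ref{congruence}), with a constant $R$ that is chosen after all the other constants in this section. The hyperplanes of the twenty types form a locally finite arrangement. If two of them cross, and have types in one pencil, then the whole pencil occurs along their intersection. Let $\Pi$ be the chamber at $O$ with $0\le\eta_j\le\xi_j$ for all $j$. A torsion-free group $\Lambda$ of type-preserving integral isometries acts cocompactly on $\Pi$, and $T_j,\omega_j$ give facets of $\Pi$. Adjacent facets are orthogonal, with two exceptions:
\begin{itemize}
\item two $S$-mirrors meet at angle $\pi/3$;
\item an odd and an even $j$-wall meet in a \emph{$j$-ridge}, at an angle $\theta\le\theta_0$.
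\end{itemize}
A $j$-ridge is \emph{principal} if $\theta=\theta_0$, and a vertex is \emph{principal} if it lies on three principal ridges. For example $O$ is principal. Since $\Pi$ has no obtuse angles it is simple, facets meet whenever their hyperplanes do, and outward normals have non-positive inner products \cite{An}.

\gap
\emph{Bending and blowing up.} For a hyperplane $F$, let $\rho_F(t)$ fix $F$ pointwise and multiply its normal by $-t$. Let $\Sigma\subset\RR^2$ be a sector with acute angle $\theta$, bounded by unit vectors $a$ (even) and $a'$ (odd). For $t,t'>0$ put $s=\rho_a(t)\rho_{a'}(t')$. Its eigenvalues satisfy
\begin{equation}\label{eigen}
\lambda\mu=tt',\qquad(\lambda-1)(\mu-1)=(1+t)(1+t')\sin^2\theta.
\end{equation}
Suppose $\lambda>\mu>1$. The cone $\Sigma\cup\rho_a(t)\Sigma$ has angle less than $\pi$ and is bounded by $a'$ and $sa'$. So it is a fundamental domain for $s$ on a quadrant $x,y>0$, in coordinates where $s(x,y)=(\lambda x,\mu y)$.

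Transport the squared norm from $\Sigma$ to the sectors $s^k\Sigma$ and $s^k\rho_a(t)\Sigma$. This gives an $s$-invariant, piecewise quadratic $G$ on the quadrant. It is $C^1$, because adjacent pieces differ by a multiple of the square of the equation of their common side. Hence it is convex. By invariance and homogeneity, $G$ and its gradient tend to $0$ along $y=0$, $x>0$. Also $G(\lambda^kx,y)=G(x,\mu^{-k}y)\to0$, so $G$ decreases to $0$ as $x$ increases. The quotient of $\{x>0,\ y\ge0,\ G\le1\}$ by $s$ is a compact annulus.

Let $E=(s-\mu)/(\lambda-\mu)$ be the projection to the $\lambda$-eigenline. Direct calculation gives
$$\kappa:=-\langle a,Ea\rangle=\frac{\mu-1+(1+t')\sin^2\theta}{\lambda-\mu},\qquad
\kappa':=-\langle a',Ea'\rangle=\frac{\mu-1+(1+t)\sin^2\theta}{\lambda-\mu}.$$

\begin{lemma}\label{param}
Fix $\theta$ and $\kappa>0$. For every large $\lambda$ there are $t,t'>0$ that realize $\kappa$ and $\lambda$, with $\lambda>\mu>1$. As $\lambda\to\infty$, both $t/\lambda$ and $\kappa'$ tend to infinity.
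\end{lemma}
\begin{proof}
Set $\mu=(\kappa\lambda+1-(1+t')\sin^2\theta)/(1+\kappa)$ and $t=\lambda\mu/t'$. The second equation in (\ref{eigen}) becomes a quadratic equation for $t'$. After division by $\lambda\mu$ it converges to $1=(1+1/t')\sin^2\theta$, which has the simple root $\tan^2\theta$. So there is a root nearby. Then $\mu/\lambda\to\kappa/(1+\kappa)$, and $t$ has order $\lambda^2$.
\end{proof}

Choose $0<\epsilon<1$ so that disjoint hyperplanes of the arrangement are more than $2\epsilon$ apart. Apply (\ref{param}) with $\theta_0$ and $\kappa_j=1/(8\cosh^2d_j)$, and one large $\lambda=2^{9m}$. This gives $t_j,t_j',\mu_j$ with
$$\kappa_j'>1,\qquad t_j>2\lambda/\epsilon^2.$$
The Galois conjugate of $\kappa_j\in\QQ(\sqrt5)$ is positive, being a ratio of values of a definite form. So, by (\ref{param}), the conjugate quadratic equation also has real roots. Thus $K=\QQ(\sqrt5,t_1',t_2',t_3')$ is totally real. For the angles $\theta<\theta_0$ and the same $t_j,t_j'$, equation (\ref{eigen}) shows that the eigenvalues satisfy $\lambda_\theta>\lambda$ and $1<\mu_\theta<\lambda_\theta$.

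Take eight copies $\Pi_\delta$ of $\Pi$, with $\delta\in\{\pm\}^3$, and delete the $j$-ridges. Suppose $\delta,\delta'$ differ only in the $j$-th place and $\delta_j=+$. Glue $\Pi_\delta$ to $\Pi_{\delta'}$ along each $j$-wall $F$, as follows. If $F$ is even, place $\Pi_{\delta'}$ next to $\Pi_\delta$ using $\rho_F(t_j)$. If $F$ is odd, place $\Pi_\delta$ next to $\Pi_{\delta'}$ using $\rho_F(t_j')$. The maps for orthogonal facets commute and preserve each other's hyperplanes. So the result is a projective manifold bounded by $S$- and $T$-mirrors, each with its hyperbolic reflection.

Near a point that lies on $j$-ridges for $j\in J$, the vector space splits orthogonally into the normal planes of these ridges and a complement. All other facets through the point have normals in the complement. In each normal plane we see the quadrant $x_j,y_j>0$ modulo $s_j$, with its function $G_j$. Enlarge each quadrant to $x_j>0$, $y_j\ge0$, and make $y_j=0$ the mirror of $y_j\mapsto-y_j$. After dividing by $\Lambda$ we obtain a compact projective $6$-manifold $X$ bounded by mirrors.

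Let $q=\sqrt{-\langle\cdot,\cdot\rangle}$ on each copy of $\Pi$. In the model above, $q^2$ is a function of the complement minus $\sum G_j$. So $q$ extends to a positive, $C^1$, concave, monotone function on $X$. The distance $r_j$ from the subspace spanned by a nearby $j$-ridge satisfies $\sinh^2r_j=G_j/q^2$.

\begin{lemma}\label{uj}
There are positive, concave, monotone functions $u_1,u_2,u_3$ on $X$, defined up to powers of $\lambda$, with the following properties.
\begin{itemize}
\item[1)] Around a principal $j$-ridge, for a $K$-rational scaling of $x_j$, we have $u_j\le x_j$, with equality when $r_j$ is small. In the local model $u_j/x_j\to0$ as $r_j\to\infty$.
\item[2)] Suppose $u=(u_1u_2u_3)^{1/3}$ is affine on a segment. Then $q$ is not proportional to $u$ on it. Moreover some subsegment lies within a fixed distance of a principal vertex, and has $u_j=x_j$ for all $j$.
\end{itemize}
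The constants do not depend on $R$.
\end{lemma}
\begin{proof}
First we define $w_j$ outside a fixed neighborhood $r_j\le b_0$ of the $j$-ridges. Near an even $j$-wall let $d$ be the distance to it. Let $\ell$ be the linear function that equals $-q\sinh d$ on the side $\delta_j=+$, and hence $t_jq\sinh d$ on the other side. On these two sides put, respectively,
$$w_j=q+\frac{\max(\epsilon q+\ell,0)^2}{4q},\qquad
w_j=\min\left\{\Bigl(1+\frac{\epsilon^2}4\Bigr)q+\frac\epsilon2\ell,\ \lambda q\right\}.$$
These agree to first order along the wall. They equal $q$ and $\lambda q$ when $\sinh d\ge\epsilon$, and we extend by those values. Across an odd $j$-wall the branch changes by the factor $\lambda$.

A function $q\psi$ is strictly concave transverse to rays if $\operatorname{Hess}\psi<\psi g_{\HH}$. For $p=\ell/q$ on the first side, $\operatorname{Hess}p=p\,g_{\HH}$ and $|dp|^2=1+p^2$. So this inequality holds for $\psi=1+(\epsilon+p)^2/4$ with $-\epsilon\le p\le0$. Every other facet that meets the layer $\sinh d\le\epsilon$ in the domain of $w_j$ is orthogonal to the wall, so its gluing map or reflection preserves $\ell$. Hence $w_j$ is concave and monotone, and strictly concave on each $\Pi_\delta$.

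Around a $j$-ridge, $w_j\circ s_j=\lambda w_j$. The function $x_j^\beta q^{1-\beta}$ with $\beta=\log\lambda/\log\lambda_\theta$ transforms in the same way. Here $\beta\le1$, with equality exactly for principal ridges. The outward normal of a mirror has non-positive inner products with those of the two walls, so it projects into the closed sector, where $x_j\ge0$. Thus $x_j^\beta q^{1-\beta}$ is monotone. Its ratio to $w_j$ tends to infinity with $r_j$. Scale $x_j$ so that the ratio is less than $1$ for $b_0\le r_j\le b_0+1$, and choose $b_1$ so that it exceeds $1$ for $r_j\ge b_1$. Let $u_j$ be $x_j^\beta q^{1-\beta}$ for $r_j\le b_0$, the minimum of the two functions for $b_0\le r_j\le b_1$, and $w_j$ elsewhere. This gives (1).

If $u$ is affine on a segment, then the $u_j$ are affine and proportional on it. Pass to a subsegment on which each $u_j$ is given by one formula, $y_j=0$ exactly for $j\in J$, and forgetting the $x_j$ with $j\in J$ maps the subsegment into a face of one $\Pi_\delta$. If $q$ is proportional to $u$, then this image lies in a ray. For $j\in J$ the formula for $u_j$ then makes $x_j$ proportional to $q$, so the subsegment lies in a ray, a contradiction. If some $u_j$ is given by $w_j$, or by $x_j^\beta q^{1-\beta}$ with $\beta<1$, then $q$ is proportional to $u_j$. Hence $u_j=x_j$ for all $j$, within distance $b_1$ of three principal ridges. Since $R$ is large these meet at a vertex.
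\end{proof}

\gap
\emph{Thickening.} Adjoin a coordinate $y_0$ to the charts of $X$, and let it be rescaled on overlaps in the same way as $u$. The part of $X$ within distance $b_2$ of a principal vertex is the quotient by $A=\langle s_1,s_2,s_3\rangle$ of a region in
$$\{x_j>0,\ y_j\ge0,\ \textstyle\sum G_j\le x_0^2\tanh^2b_2\}$$
bounded by $A$-translates of mirrors of $\Pi$. Here $s_j$ acts on $V$ as in (\ref{bounded}). It permutes the $\sigma_n$ and preserves their colors, because $\lambda=2^{9m}$. By (\ref{uj}) and equation (\ref{hbound}), we may choose $b_2$ so that this ball contains the subsegments in (\ref{uj}), and $7u<h$ near its frontier. Define $N'$ by
$$0\le y_0\le\min(h,7u)\ \text{ over these balls},\qquad0\le y_0\le7u\ \text{ elsewhere}.$$
The new mirrors are $y_0=0$ and those of the $\sigma_n$.

Consider an $S$- or $T$-mirror in one of the balls, with outward unit normal $v$ and $\alpha=2\langle v,\cdot\rangle$. The component $v^j$ of $v$ in the $j$-th plane lies in the closed sector. By (\ref{congruence}) it is a non-negative multiple of $a'$ for an $S$-mirror, and of $a$ for a $T$-mirror. Thus $x_j(v)\ge0$ and $\alpha(e_j)\le0$, and $\alpha(e_j)x_j(v)$ equals $-2\kappa_j'|v^j|^2$ or $-2\kappa_j|v^j|^2$ respectively. These facts are unchanged by the action of $A$. Since $\sum|v^j|^2\ge1$, the numbers $\alpha(v_n)$ and $\alpha_n(v)$ are negative, and
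\begin{equation}\label{products}
\alpha(v_n)\alpha_n(v)=8\kappa_j\cosh^2d_j=1\ \text{ for }T_j,\qquad\alpha(v_n)\alpha_n(v)>4\ \text{ for }S.
\end{equation}

We claim $q$, $u$, and $cu-y_0$ with $c\ge7$ are monotone at the mirror of $\sigma_n$. Write $v_n=14f_0+p$. A ray in the direction $p$ stays in the ball, because $\alpha(p)\le0$ for every mirror of $X$ and the $G_j$ decrease to $0$. Far along it $u=(x_1x_2x_3)^{1/3}$, whose slope tends to $4$. By concavity, $u$ has slope at least $4$ and $q$ has slope at least $0$ along the whole ray. Since $4c>14$ the claim follows.

Next we remove the faces where an $S$-mirror $(\alpha,v)$ meets the mirror of some $\sigma_n$. The stabilizer in $A$ of such a face $\Phi$ is trivial, since only powers of $s_1s_2s_3$ preserve $\sigma_n$. So $\Phi$ is compact, and there are finitely many orbits of them. By equation (\ref{products}) there is a positive combination $\psi$ of $-\alpha$ and $-\alpha_n$ with $\psi(v),\psi(v_n)>0$. Near $\Phi$ it is non-negative on $N'$ and vanishes only on $\Phi$. If another $S$- or $\sigma$-mirror $(\alpha',v')$ meets $\Phi$ then $\psi(v')>0$. The only other mirrors that meet $\Phi$ are $y_k=0$ with $k\ne0$ and $\psi(f_k)=0$. Let $\|\cdot\|$ be the Euclidean norm in our coordinates. For small $\epsilon'$ the function $\psi-\epsilon'\|\cdot\|$ is concave and monotone near $\Phi$. Delete the small neighborhood of $\Phi$ where it is negative, and its translates. Call the result $N$.

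\begin{proof}[Proof of (\ref{bounded})]
The mirrors through a point of $N$ are some of $y_1,y_2,y_3=0$, whose reflections commute with the others, together with a subset of one of the following:
\begin{itemize}
\item two $S$-mirrors and $y_0=0$;
\item a $T$-mirror and $y_0=0$;
\item a $T$-mirror and three $\sigma$-mirrors, with diagram $D_4$ by equation (\ref{products}).
\end{itemize}
A mirror of type $T_j$ does not meet $y_j=0$. Let $Q=W(D_4)\times S_3\times\langle\beta_1,\beta_2,\beta_3\rangle$, where the last factor is $(\ZZ/2)^3$, and let $\iota$ be the generator at the central node of $D_4$. Label the $T$-mirrors by $\iota$, and the $\sigma$-mirrors by the other three generators according to color. Label the types $\omega_1,\omega_j,\omega_1+\omega_j$ by $(12),(23),(13)\in S_3$. Label $y_j=0$ by $\beta_j$, and $y_0=0$ by $\iota\beta_1\beta_2\beta_3$. Each local reflection group injects into $Q$.

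Form $M_0$ from $Q\times N$ by identifying $(\gamma,x)$ with $(\gamma r,x)$ when $x$ is on a mirror labelled $r$. By (\ref{reflect}) this is a compact projective manifold with locally convex boundary. Indeed, $N$ is cut out of a chamber by the monotone functions $7u-y_0$ and $\psi-\epsilon'\|\cdot\|$, all of which increase in the direction $-f_0$. There is no segment on which $\psi=\epsilon'\|\cdot\|$. If $y_0=7u$ on a segment, then (\ref{uj}) gives a point of it where $y_0=7(x_1x_2x_3)^{1/3}>h$, which is not in $N$. So the boundary is strictly convex.

The function $U=(q\,u\,(8u-y_0))^{1/3}$ is monotone, so it extends to a concave function on $M_0$. If it is affine on a segment in $N$ then $q$ and $u$ are affine and proportional, and $y_0$ is a multiple of them. This contradicts (\ref{uj}). So $M_0$ is properly convex by (\ref{koszul}). The transition maps and reflections are defined over $K$, and multiply $U$ by powers of $\lambda^{2/9}\in\QQ$. Hence the normalized holonomy is defined over $K$.

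Let $\Gamma_1$ consist of the lifts of elements of $Q$ to $\Omega_0$, and use the chart at $O$. Let $\tau_j,\tau_j'$ be the reflections in $T_j,\omega_j$. They have support $V_j$, since $\alpha(e_0)x_0(v)$ and $\alpha(e_j)x_j(v)$ are negative, and hence $\alpha(f_j)y_j(v)>2$. Parts (1), (2) and (4) now follow from the construction. For (3), let $g$ be the product of the four reflections $y_i\mapsto-y_i$. Its image in $Q$ is $\iota$.
\end{proof}

\section{Closing up}\label{sec:close}

The notation in this section is independent of Section~\ref{sec:build}.

\begin{theorem}\label{close}
Suppose $M_0=\Omega_0/\Gamma_0$ is compact and properly convex with strictly convex boundary. Suppose it has a convexity function $U$ whose normalized holonomy is defined over a totally real field $K\ne\QQ$. Let $\Omega_1$ be the preimage of a compact subset of the interior of $M_0$. Then there is a closed properly convex manifold $\Omega/\Gamma$ of the same dimension with $\Gamma_0\subset\Gamma$ and $\Omega_1\subset\Omega$.
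\end{theorem}

Let $n=\dim M_0$. The first step is to cut $M_0$ into hyperbolic polyhedra.

\begin{lemma}\label{spline}
There is a $\Gamma_0$-invariant convex open set $D\supset\Omega_1$ with an invariant, locally finite decomposition into cells such that:
\begin{itemize}
\item[1)] each cell is a finite-sided convex polyhedron, with $K$-rational facets, in the hyperbolic space of an admissible form on $V$;
\item[2)] the forms fit together to give a $C^1$ function on the cone over $D$;
\item[3)] around a face of codimension $k$ there are $2^k$ cells, which are simplicial cones arranged combinatorially like the orthants of $\RR^k$;
\item[4)] $\Gamma_0$ acts freely on the set of faces, with finitely many orbits.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $a\in K$ with $a>n+2$ and all other conjugates negative. Call a subset of $\Omega_0$ \emph{small} if it is compact and disjoint from its non-trivial translates. By strict convexity there are finitely many orbits of covectors $c_i$ such that the caps $\{c_i\ge0\}\subset\Omega_0$ are small and miss $\Omega_1$, and the sets $\{c_i>0\}$ cover $\bdy\Omega_0$. Write $t_+=\max(t,0)$. Scale the $c_i$ so that $\Omega_2=\{\sum(c_i)_+^2\le4aU^2\}$ misses $\bdy\Omega_0$.

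At each point of $\Omega_2$ there is a covector $\ell\ge U$ with equality at that point. By strict concavity and cocompactness there is $0<\delta<1$ such that all the sets $\{\ell\le(1+\delta)U\}$ are small. Choose finitely many orbits of such covectors $\ell_i$, and define
$$G(x,t)=\sum_i(t-\ell_i(x))_+^2+\sum_i(c_i(x))_+^2-at^2\qquad\text{for }0<t\le(1+\delta)U(x).$$
The sums are locally finite. If there are enough $\ell_i$, then $G>0$ when $t=(1+\delta)U(x)$. Also $G>0$ outside $\Omega_2$. These properties survive small equivariant perturbations, so we may take the covectors to be $K$-rational and generic. Write $\lambda_i$ for the covectors $t-\ell_i$ and $c_i$ on $V\oplus\RR$. Those that are non-negative at one point belong to different orbits, so they can be perturbed independently.

The set $\{G<0\}$ is an open convex cone on which $\sqrt{-G}$ is concave. Let $D$ be its projection; it contains the complement of the caps. For $x\in D$, at a critical point of $G(x,\cdot)$ with $G<0$,
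$$\sum(t-\ell_i)_+=at,\qquad\sum(t-\ell_i)_+^2<at^2.$$
By Cauchy--Schwarz more than $a$ of the $t-\ell_i$ are positive. Hence $G(x,\cdot)$ is strictly convex there, so it has a unique minimum $t(x)$, and $G(x,t(x))$ is $C^1$.

The cells are the closures of the open sets on which the set $S$ of positive $\lambda_i(x,t(x))$ is constant. By genericity the $\lambda_i$ with $i\in S$ span, so $G_S=\sum_S\lambda_i^2-at^2$ is admissible. The graph of $t(x)$ over the cell lies in the hyperplane $\bdy_tG_S=0$, which is orthogonal to a spacelike vector. This hyperplane projects isomorphically to $V$, and gives an admissible form there. In its hyperbolic space the sign conditions on the $\lambda_i$ define a convex set. On this set $G=G_S<0$, so it cannot leave the domain of $G$, and it is the cell. Each cell lies in a small set, which gives finiteness and (4). By genericity the $\lambda_i$ that vanish at a point of the graph are independent on $\bdy_tG_S=0$. This gives (3).
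\end{proof}

Let $F$ be a face of codimension $k\ge0$, with linear span $V_F$ and hyperbolic space $\HH_F$. By (2), the forms of the cells around $F$ agree on $V_F$ and give it the same orthogonal complement. These cells are locally $V_F+\sum_i\RR_{\ge0}\,v_i^{\pm}$, for $k$ pairs of vectors $v_i^+,v_i^-\in V_F^\perp$ and all choices of signs. Given $\epsilon\in\{\pm1\}^k$, replace $v_i^\pm$ by $\epsilon_iv_i^\pm$, and keep the same form on each cone. We call this the \emph{twisted star} $(F,\epsilon)$.

The cones on $k$ such pairs tile $\RR^k$ if and only if the determinants $\det(v_1^\pm,\dots,v_k^\pm)$ are non-zero, and change sign whenever one superscript is changed \cite{STW}. Twisting preserves this condition, and does not change the spans of the faces. So the cones of a twisted star tile $V$, and their forms still give a $C^1$ function. Along a face parallel to $V_{F'}$, where $F'\supset F$, a twisted star of $F$ looks like the twisted star of $F'$ given by restricting $\epsilon$. The closed manifold will be locally modelled on twisted stars.

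\gap
We need two facts about the lattice of an admissible form. It is virtually compact special, so its quasiconvex subgroups are separable and virtually compact special \cite{BHW}. Secondly, in a hyperbolic, virtually compact special group, a malnormal family of quasiconvex subgroups has closures that form a malnormal family in the profinite completion \cite[\S3]{WZ}.

\begin{lemma}\label{burnside}
Suppose $H_1,\dots,H_m$ is a malnormal family of quasiconvex subgroups of a hyperbolic, virtually compact special group $G$. Let $E_i$ be a finite $H_i$-set of cardinality $d$, independent of $i$. Then there are $N>0$ and finite $G$-sets $E_+,E_-$ such that $NE_i\sqcup E_-\cong E_+$ as $H_i$-sets, for every $i$.
\end{lemma}
\begin{proof}
By separability the action on $E_i$ extends to the closure $\overline H_i\subset\widehat G$. In the profinite space of closed subgroups of $\widehat G$, consider the compact set of those that are conjugate into some $\overline H_i$. Assign to such a subgroup the number of fixed points of its conjugate on $E_i$. By malnormality, and because the cardinalities agree, this function is well defined. Its level sets are compact, so it depends only on the conjugacy class of the image of the subgroup in some finite quotient of $G$. Burnside's table of marks for that quotient is invertible over $\QQ$. So a multiple of the function is the difference of the fixed point counts of two finite $G$-sets. Fixed point counts determine a finite $H_i$-set.
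\end{proof}

Fix a face $F$ and a point $o\in F$. Let $\Acal$ be the set of hyperplanes of $\HH_F$ spanned by facets of $F$. No rational subspace is degenerate. Hence there is $c$ with the following property. If some members of $\Acal$ pass within distance $b$ of $x$, then either they have a common point within $b+c$ of $x$, or they have no common point and $d(x,o)\le b+c$. Let $r$ be so large that the ball of radius $r$ about $o$ meets every face of every subarrangement of $\Acal$.

Take $R$ much larger than $r$. Let $\Lambda$ be a torsion-free lattice for which (\ref{congruence}) applies to the hyperplanes $\Lambda\Acal$ with constant $2R$, and put $Y=\HH_F/\Lambda$. Wherever nearby hyperplanes have no common point, they form a copy of a subfamily of $\Acal$, and this locates a copy of $o$ up to bounded error. So, after increasing $c$, we can choose a $\Lambda$-invariant set of \emph{centers}, including $o$, such that:
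\begin{itemize}
\item centers are more than $R/4$ apart, and within distance $R/2$ of a center the arrangement is a copy of a subfamily of $\Acal$ about $o$;
\item if the hyperplanes within distance $b\le R/10$ of $x$ have no common point, then there is a center within $b+c$ of $x$.
\end{itemize}
The closed balls of radius $r$ about the centers are the \emph{central balls}.

A \emph{pleated hypersurface} is a closed manifold $B$ with a co-oriented immersion into $Y$ that is locally the boundary of a convex polyhedron bounded by hyperplanes of $\Lambda\Acal$.

\begin{lemma}[filling]\label{fill}
Suppose $R$ is sufficiently large in terms of $\Acal$ and $r$, and $B$ is a pleated hypersurface such that:
\begin{itemize}
\item[1)] over a generic point of each hyperplane, equally many sheets of $B$ face each way;
\item[2)] over each central ball $\beta$, it bounds a disjoint union $W_\beta$ of intersections of $\beta$ with convex polyhedra.
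\end{itemize}
Then for some $N>0$, the union of $N$ copies of $B$ bounds a compact manifold $W$ immersed in $Y$. The number of sheets of $W$ over a generic point is constant. Over $\beta$ it consists of $N$ copies of $W_\beta$ and some copies of $\beta$.
\end{lemma}
\begin{proof}
Let $\Phi$ be a closed face of the arrangement $\Lambda\Acal$. Its stabilizer $G$ acts cocompactly on $\Phi$ and trivially on the normal directions. Let $X_\Phi$ be the union of the relative boundary of $\Phi$ and its intersections with the central balls.

We claim the components of $X_\Phi$ are simply connected, and their stabilizers give a malnormal family of quasiconvex subgroups of $G$. Near a center, $X_\Phi$ is a union of convex sets whose nerve is a cone, by the choice of $r$. Elsewhere, at a scale proportional to $R$, it is a union of convex sets with a common point. There are finitely many local models. So there are $\delta,c'>0$, independent of $R$, such that loops in $X_\Phi$ of length at most $\delta R$ are contractible in $X_\Phi$, and points of $X_\Phi$ at distance $b\le\delta R$ are joined in $X_\Phi$ by a path of length at most $b+c'$. A path in $X_\Phi$ that is shortest in its homotopy class is therefore a $\delta R/3$-local $(1,c')$-quasigeodesic of $\HH_F$. For large $R$ it is a quasigeodesic, with constants independent of $R$. Thus the components are simply connected and uniformly quasiconvex. They are more than $\delta R$ apart. A non-trivial element that preserves two of them would have its axis uniformly close to both, which is impossible. This proves the claim.

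By (1), the number of sheets of $W_\beta$ over a generic point of $\beta$ is constant. Add copies of the balls so that it is the same number $d$ for all of them. We extend $W$ over neighborhoods of the faces of the arrangement in $Y$, one at a time in order of increasing dimension, keeping the number of sheets constant.

Consider a face $\Phi/G$. Over its interior $B$ is a finite covering, and each sheet has a one-sided collar of constant shape. So the part of $W$ next to $B$ extends as this collar. The interior points of $W$ over $\Phi/G$ form a covering $E$ of a regular neighborhood of $X_\Phi/G$. Its degree is $d$ minus the number of collar sheets that cover a chosen adjacent chamber, so it is constant. It remains to extend $E$ to a covering of $\Phi/G$, and thicken this in the normal directions. If $X_\Phi$ is empty we use a trivial covering, after adding copies of $Y$ to $W$ so that the required degree is non-negative.

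Otherwise the claim and (\ref{burnside}) give finite coverings $E_\pm$ of $\Phi/G$ with $NE\sqcup E_-\cong E_+$ over $X_\Phi/G$. By separability there is a finite, possibly disconnected, covering $Y'\to Y$ whose restriction to $\Phi/G$ has the form $E_-\sqcup E'$. Replace $B$ by $NB$, and replace $W$ by $NW$ together with the part of $Y'$ over the region already treated. Then $E$ is replaced by $NE\sqcup E_-\sqcup E'$, which extends as $E_+\sqcup E'$. After finitely many steps $W$ is defined over all of $Y$.
\end{proof}

\begin{proof}[Proof of (\ref{close})]
All choices are made $\Gamma_0$-equivariantly. Choose points $o_F\in F$, and one constant $c$ for all faces. In order of \emph{decreasing} dimension choose constants $b_F\ll r_F\ll R_F$ and a lattice $\Lambda_F$, with $r_F,R_F,\Lambda_F$ as in (\ref{fill}). We require that
$$F^\flat=\{x\in F:d(x,o_F)\le r_F\}$$
contains $F\cap\Omega_1$. Let $\Lambda_F$ act trivially on $V_F^\perp$. When $F'$ is a proper face of $F$ we also require $b_{F'}\gg R_F$ and $\Lambda_{F'}\subset\Lambda_F$. The inclusion holds after passing to a subgroup of finite index, because everything is $K$-rational. Put $Y_F=\HH_F/\Lambda_F$.

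In order of \emph{increasing} dimension we construct compact hyperbolic manifolds with corners $Z(F,\epsilon)$, immersed isometrically in $Y_F$, one for each twisted star. They have the following properties.
\begin{itemize}
\item[a)] The boundary of $Z(F,\epsilon)$ is the union of the $Z(F',\epsilon')$, where $F'$ is a proper face of $F$ and $\epsilon'$ extends $\epsilon$. Near $Z(F',\epsilon')$ the pieces fit together as in the twisted star $(F',\epsilon')$.
\item[b)] The number of sheets of $Z(F,\epsilon)$ over a generic point of $Y_F$ is constant, and independent of $\epsilon$.
\item[c)] The untwisted pieces $Z(F,1)$ contain disjoint copies of the $F^\flat$, which fit together as in a positive number of disjoint copies of $D/\Gamma_0$.
\item[d)] Suppose $x$ is in the universal cover of $Z(F,\epsilon)$, and the facets within distance $b\le b_F$ of $x$ span hyperplanes with no common point. Then $x$ is in one of the copies of $F^\flat$, within $b+c$ of $o_F$.
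\end{itemize}
For a vertex $F$ each $Z(F,\epsilon)$ is a point. Suppose the pieces of dimension less than $k=\dim F$ have been constructed. Those listed in (a) form a pleated hypersurface $B$ in $Y_F$. For each facet $F'$ of $F$ there are two extensions $\epsilon'$, and the corresponding pieces face opposite ways. So (b) gives the first hypothesis of (\ref{fill}).

For the second, take $x\in B$ over a central ball $\beta$. Suppose first that the situation in (d) occurs, with $b\le R_F/100$, at a point of a facet of $B$ within $R_F/100$ of $x$. By (c) a large neighborhood of $x$ lies in a copy of $\bdy F$. Since centers are far apart, $\beta$ is the ball about $o_F$. We fill the whole part of this copy that lies in $\beta$ by one copy of $F^\flat$. We insert $F^\flat$ in this way for every copy in (c).

Otherwise let $\delta_i$ be the distance in $B$ from $x$ to the $i$-skeleton, so $\delta_{k-1}=0$ and $\delta_{-1}=\infty$. Take the largest $i$ with $\delta_{i-1}>10k(\delta_i+r_F+c)$. Then $\delta_i$ is bounded in terms of $k,r_F,c$, so we may assume it is much smaller than $R_F$. Let $y$ be a nearest point of the $i$-skeleton, and put $b=\delta_i+3kr_F$. In each facet of $B$ at $y$, the hyperplanes of its own facets within distance $b$ have a common point within $b+c$ of $y$. If one of these facets missed $y$, then moving from $y$ towards that point would reach the $(i-1)$-skeleton within distance $b+c$. This contradicts the choice of $i$. So out to distance $b$ from $y$ the hypersurface $B$ is the boundary of a simplicial cone. This region contains the component of $B$ over $\beta$ through $x$, which therefore bounds a convex polyhedron in $\beta$ whose hyperplanes have a common point. Use these polyhedra for the components that have not yet been filled.

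Now apply (\ref{fill}) to all $(F,\epsilon)$ with $\dim F=k$, with a common $N$, and replace everything constructed earlier by $N$ copies. This gives (a) and (c). Add copies of $Y_F$ to obtain (b). In the situation of (d), the point $x$ is within $b+c$ of a center, so the ball of radius $b$ about it lies over a central ball. There the only sheets whose hyperplanes have no common point are the copies of $F^\flat$. This proves (d) and completes the induction.

By (a) the union of the pieces is a closed manifold, locally modelled on twisted stars. The transition maps lie in $\Gamma_0$ and the $\Lambda_F$, so they are linear and preserve the forms. The square root of minus the form is $C^1$, and is strictly concave on each cell. Thus it is a convexity function, and each component is properly convex by (\ref{koszul}). We may assume $\Omega_1$ is connected and has non-empty interior. By (c) some component contains $\Omega_1/\Gamma_0$. Its developing map extends the inclusion of $\Omega_1$, and its holonomy group contains $\Gamma_0$.
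\end{proof}

\section{Hexagons at infinity}\label{sec:hex}

Apply (\ref{close}) to the manifold in (\ref{bounded}), with $\Omega_1$ containing $\Gamma_1(e_0+P)$. This gives a closed properly convex $7$-manifold $M=\Omega/\Gamma$. The group $\Gamma$ contains $\gamma A\gamma^{-1}$ for every $\gamma\in\Gamma_1$.

\begin{lemma}\label{irred}
$M$ is irreducible.
\end{lemma}
\begin{proof}
Otherwise a subgroup of finite index preserves a subspace $0\ne W\ne V$. The eight weights of $A$ are distinct. So $W$ and $rW$ are spanned by basis vectors, for $r=\sigma,\tau_1,\tau_2,\tau_3$. Hence if $W$ contains one basis vector of $V_i$ then it contains $V_i$. The subspaces $V_i$ overlap, so $W=V$.
\end{proof}

Suppose from now on that $\Gamma$ acts geometrically on a $\CAT(0)$ space $Y$. If $L\subset\Gamma$ is free abelian then $\Min(L)=(L\otimes\RR)\times Y_L$, and $Z(L)/L$ acts geometrically on $Y_L$, where $Z(L)$ is the centralizer; see \cite[II.7]{BH} and \cite{Ru}. The boundary of a $\CAT(0)$ space is given the angle metric. It is $\CAT(1)$, so a closed local geodesic has length at least $2\pi$, and the boundary of a product is the spherical join \cite[II.9]{BH}.

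Put $z=s_1s_2s_3$ and $L_0=\langle z\rangle$. For $j=1,2,3$ put $L_j=\langle s_k:k\ne j\rangle$. Then $V_i$ is a weight space of $L_i$, and a reflection with support $V_i$ commutes with $L_i$.

\begin{lemma}[flats branch]\label{branch}
Let $r$ be one of $\sigma,\tau_j,\tau_j'$, with support $V_i$. Let $\gamma\in\Gamma_1$ and $L=\gamma L_i\gamma^{-1}$. In $\bdy Y_L$, every point of the sphere given by $\gamma A\gamma^{-1}$ is at angle $\pi$ from every point of the sphere given by $\gamma rAr\gamma^{-1}$.
\end{lemma}
\begin{proof}
After replacing $\Gamma,\Omega$ by $\gamma^{-1}\Gamma\gamma,\gamma^{-1}\Omega$ we may assume $\gamma=1$. Each $e_k\notin V_i$ spans a weight space of $L$. Let $W$ be the sum of these lines and $V_i$. Then $Z(L)$ preserves each summand, and acts properly on $\Omega\cap\PP W$, which contains $[e_0+e_1+e_2+e_3]$. The projections of $W$ to the summands are limits of multiples of elements of $L$. So $\Omega\cap\PP W$ is the join of the points $[e_k]$ and a properly convex open set $\Omega'\subset\PP V_i$. The group $L$ acts trivially on $\Omega'$ and cocompactly on the fibers over it. Hence $Z(L)/L$ acts properly on $\Omega'$.

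A subgroup of finite index in $A$ has only the coordinate lines as eigenlines in $V_i$, and $r$ moves each of them to a line that is not a coordinate line. So no finite index subgroups of $A$ and $rAr$ commute on $V_i$, or have a common eigenline there.

If $i\ne0$ then $\Omega'$ is a plane. So, up to finite index and finite kernel, $Z(L)/L$ is a finitely generated surface group. It is not virtually abelian, so it is word hyperbolic, and so is $Y_L$. The images of $s_i$ and $rs_ir$ have no common non-trivial power. Thus their endpoints are distinct, and are at angle $\pi$.

If $i=0$, consider the group generated by $A$ and the reflections in the facets of $P$. A subgroup of finite index lies in $Z(L)$. The translates of $\PP(P)$ lie in $\Omega'$. Their union is open by (\ref{reflect}), and is closed in $\Omega'$ because $A$ acts cocompactly on $P$. Thus $Z(L)/L$ acts cocompactly on the $3$-dimensional domain $\Omega'$. No subgroup of finite index fixes a point of $\PP V_0$, so $\Omega'$ is irreducible. By Benoist's theorem \cite{Be}, see also \cite[\S1.3]{IZ2}, this group is hyperbolic relative to virtually abelian subgroups of rank two. By \cite[Theorem 1.2.1]{HK}, $Y_L$ has isolated flats, and the boundary circle of each flat is a component of the Tits boundary. The images of $A$ and $rAr$ are not commensurable, so they give different components.
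\end{proof}

\begin{proof}[Proof of (\ref{main})]
For $\gamma\in\Gamma_1$, the translation lengths of $\gamma A\gamma^{-1}$ define a Euclidean norm on $A\otimes\RR$. Its unit sphere $S_\gamma$ embeds isometrically in $\bdy Y$. The norm depends only on the image of $\gamma$ in the finite group $Q=\Gamma_1/\Gamma_0$. By (\ref{bounded})(3), and because $g$ centralizes $A$, the norms for $\gamma$ and $\gamma\tau_j$ are equal.

In $S_\gamma$ the points $s_1,s_2,s_3$ are the vertices of a non-degenerate triangle with $z$ in its interior. Let $\theta_k(\gamma)$ be the angle at $s_k$. Let $\delta_j(\gamma)\in(0,\pi/2]$ be the distance from $z$ to the great circle of $L_j$, which contains the side opposite $s_j$. A bar denotes the average over $Q$.

First we show $\bar\delta_j\ge\pi/3$. Consider the cycle $\gamma,\gamma\tau_j,\gamma\tau_j\sigma,\dots$ of length six. In each of the six spheres take a shortest arc from $z$ to the circle of $L_j$. Two spheres related by $\sigma$ share the point $z$. Two spheres related by $\tau_j$ share the circle of $L_j$ and have the same norm, so we may use the same endpoint on this circle. Thus the arcs form a closed curve. At each endpoint the two arcs lie in the join $\bdy(L\otimes\RR)*\bdy Y_L$, for the appropriate conjugate $L$ of $L_0$ or $L_j$. They leave the first factor orthogonally, towards points of $\bdy Y_L$ that are at angle $\pi$ by (\ref{branch}). So the curve is a local geodesic, and has length at least $2\pi$. Averaging over $\gamma$ gives the inequality.

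Next we show $\bar\theta_k\le2\pi/3$ for $k=2,3$. Let $\{j,k\}=\{2,3\}$, and consider the cycle $\gamma,\gamma\tau_1',\gamma\tau_1'\tau_j',\dots$ of length six. Both reflections commute with $s_k$. So the six conjugates of $A$ contain $L'=\langle\gamma s_k\gamma^{-1}\rangle$, and give six circles in $\bdy Y_{L'}$. In each take the short arc from the image of $s_1$ to the image of $s_j^{-1}$, which has length $\pi-\theta_k$. Consecutive arcs share an endpoint, because $\tau_1'$ commutes with $s_j$ and $\tau_j'$ commutes with $s_1$. As before, (\ref{branch}) shows that they form a closed local geodesic. Averaging gives $6(\pi-\bar\theta_k)\ge2\pi$.

Now let $\{i,j,k\}=\{1,2,3\}$. The arc from $s_k$ to $z$ has some length $\rho$, and divides $\theta_k$ into two angles $\phi_i,\phi_j$ with $\sin\delta_i=\sin\rho\,\sin\phi_i$ and $\sin\delta_j=\sin\rho\,\sin\phi_j$. Hence $\delta_i+\delta_j\le\theta_k$, and equality implies $\rho=\pi/2$. For $k=2,3$ we obtain
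$$2\pi/3\le\bar\delta_i+\bar\delta_j\le\bar\theta_k\le2\pi/3.$$
So equality holds throughout. In particular $\bar\delta_1=\pi/3$, and for every $\gamma$ the point $z$ is at distance $\pi/2$ from both $s_2$ and $s_3$. But then $\delta_1(\gamma)=\pi/2$ for every $\gamma$, a contradiction. Thus $\Gamma$ is not $\CAT(0)$, and $M$ is irreducible by (\ref{irred}).
\end{proof}

\begin{proof}[Proof of (\ref{cor})]
Let $k=n-7$ and let $C$ be the cone over $\Omega$. The group $\Gamma\times\ZZ^k$ acts on $\PP(C\times\RR_+^k)$, using the normalized holonomy on $C$ and a diagonal lattice on $\RR_+^k$. The quotient is a closed properly convex manifold homeomorphic to $M\times T^k$. If its fundamental group were $\CAT(0)$, then taking $L=\ZZ^k$ would show that $Z(L)/L=\Gamma$ is $\CAT(0)$.
\end{proof}

\end{document}
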